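# Periodic Billiards in Euclidean Domains and the Two-Term Weyl Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that periodic billiard trajectories have measure zero in every piecewise smooth Euclidean domain, in every dimension and with no assumption on the curvature of the boundary. This is Ivrii's conjecture. Consequently the two-term Weyl asymptotics holds in every bounded smooth domain. The proof describes all relations between reflections in formal mirrors.

## 0. Introduction

When billiard trajectories close up on a set of positive measure, the eigenvalue counting function acquires an oscillating term of the same order as the boundary term. Ivrii [I2] computed this term for several periodic flows with reflections, and asked on which manifolds with boundary such flows exist. His geodesic example is the hemisphere. His conjecture of 1980 [I1] says that in a Euclidean domain the periodic set always has measure zero. We prove it.

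**Theorem 0.1.** *Consider countably many $C^\infty$ hypersurfaces in $\mathbb R^d$, $d\ge2$, and billiard trajectories with finitely many transversal reflections in them.*

*(i) No closed trajectory has a return map tangent to the identity to infinite order. The lines which carry a segment of a closed trajectory form a set of measure zero.*

*(ii) The rays which continue along their original line after one or more reflections form a set of measure zero.*

By [I1], measure zero of the periodic set implies the two-term asymptotics. This gives Weyl's conjecture [W].

**Corollary 0.2.** *Let $X\subset\mathbb R^d$ be a bounded domain with $C^\infty$ boundary. The number of eigenvalues below $\lambda^2$ of the Dirichlet $(-)$ or Neumann $(+)$ Laplacian is*
$$(2\pi)^{-d}\omega_d|X|\lambda^d\mp\tfrac14(2\pi)^{1-d}\omega_{d-1}|\partial X|\lambda^{d-1}+o(\lambda^{d-1}),$$
*where $\omega_d$ is the volume of the unit ball in $\mathbb R^d$.*

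Ivrii's conjecture was known for convex analytic and piecewise concave boundaries (see [SV]), for generic domains [PS], for period three [R, V], and for period four in the plane [GK]. For planar algebraic tables it was known for odd periods when the mirrors avoid the circular points [G1], and for very general curves [We]. The survey [K] lists Corollary 0.2 as open.

The first sentence of (i) is the conjecture of Safarov and Vassiliev. It is sharp, since tangency of any finite order occurs [C]. Part (ii) is Plakhov's invisibility conjecture [P].

## 1. Discussion and plan

At a density point of the periodic set, Taylor expansion gives formal mirrors whose reflections compose to the identity on lines. Such relations do exist:

* flat mirrors satisfy the relations of the isometry group;
* a reflection repeated at the same point cancels;
* reflections in confocal quadrics commute;
* reflection in a cone commutes with reflection in a hypersurface which is rotationally symmetric about the vertex of that cone.

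The last family includes a cone with a concentric sphere, and the pair $\Gamma_1\times\mathbb R^b$, $\mathbb R^a\times\Gamma_2$. We prove that these generate all relations. In each of them the reflections in the tangent hyperplanes multiply to the identity, and this cannot happen along a closed trajectory of positive length.

Section 2 makes this reduction. The rest of the paper shows that, in a chain which cannot be shortened, each reflection point is as independent of the preceding ones as possible. A dependence can pass through a reflection only if the two mirrors concerned commute. In Section 3 we prove this for transcendental mirrors, where dependence is measured by transcendence degree. For algebraic mirrors dependence is a relation between discriminants; Section 4 supplies the geometry needed to treat it. Section 5 combines the two by induction.

The study of complex billiards with open sets of periodic orbits is due to Glutsyuk, who classified the planar ones of period four [G2]. We use Melrose's pair of involutions at glancing lines [M], and adapt Berger's argument on caustics [B] to degenerate hypersurfaces. Besides classical algebra and geometry, the proof uses one deep result.

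**Theorem 1.1** (Bialy–Mironov [BM1, BM2], Glutsyuk [G3, §1.2]). *Let $\alpha$ be a non-geodesic real algebraic arc in the Euclidean plane or on the sphere. Suppose that reflection in $\alpha$ preserves a real homogeneous polynomial of even degree in the moment $x\wedge v$, non-constant on $|v|=1$. Then $\alpha$ lies in a conic.*

## 2. Formal billiards

### 2.1. Mirror points

Put $n=d-1$ and let $\mathrm{Gr}$ be the Grassmannian of lines in $\mathbb P^d$. The Euclidean form is extended bilinearly. A hyperplane $H$ with normal $N$ is *null* if $S(H):=|N|^2=0$; this includes the hyperplane at infinity.

All fields contain $\mathbb C$. A *differential field* carries a distinguished $2n$-dimensional space of derivations, closed under brackets. We call these derivations *geometric*; differentials and ranks refer to them. We pass freely to algebraic extensions, completions and composita. "Free" means algebraically independent.

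A *line* $\ell$ is a line $y_j=p_j+q_jy_d$ $(j\le n)$ over such a field for which $dp,dq$ are independent. Its field is $L=\mathbb C(p,q)$. A *mirror point* on $\ell$ is a point $x\in\ell$ with $\operatorname{rank}dx=n$. In terms of $r=x_d$ this is the classical shock wave equation
$$(\partial_{q_j}-r\partial_{p_j})\,r=0,\qquad j=1,\dots,n. \tag{2.1}$$
Then $x$ describes a hypersurface transversal to $\ell$: one coordinate is a function of the other $n$, which we denote by $s$.

Let $K_x$ be the field generated by $x$ and all derivatives of this function, and put $M_x=K_x(q)\supset L$. The operators in (2.1) are the *pencil derivations* of $x$. They kill $K_x$ and act on $M_x$ as $\partial/\partial q_j$. If $r$ is algebraic over $L$, then $x$ is the generic point of an algebraic hypersurface, and we call it *algebraic*. Otherwise $x$ is *transcendental*, and its coordinates are algebraically independent over $\mathbb C$.

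We call $x$ *real* if $(K_x,x,\partial_s)$ is isomorphic to the data obtained from a hypersurface given by a real formal power series. The isomorphism class is the *mirror* of $x$. In this case:

* $K_x$ has no constants besides $\mathbb C$;
* the tangent hyperplane $H_x$ is not null;
* the second fundamental form $\mathrm{II}$ is diagonalizable, with mutually orthogonal eigenspaces.

We write $\nu$ for the unit normal and $R_x$ for the reflection in $H_x$. If $\mathrm{II}=0$, the mirror is a fixed hyperplane. **Unless called flat, mirrors are real and non-flat.** An algebraic mirror is identified with its projective hypersurface. Local differential geometry is applied to the Taylor series of a mirror at its generic point.

**Lemma 2.1.** *Let $y,z$ be mirror points, and let $K_z$ have constants $\mathbb C$. If the coordinates of $z$ are algebraically dependent over $K_y$, and the pencil derivations of $y$ have rank $n$ on $z$, then $z$ is algebraic.*

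*Proof.* These derivations kill the coefficients of a linear relation between monomials in $z$, and on $K_z$ they span the $\partial_s$. So all derivatives of the monomials satisfy the same relation. By the Wronskian criterion the monomials are dependent over $\mathbb C$. ∎

We also need the lens equation. Let $v=\xi-\eta\nu$ and $v'=\xi+\eta\nu$ be the unit directions before and after reflection at $x$, and let $y=x-rv$, $y'=x+r'v'$. Suppose that a variation moves $x$ by $w\neq0$ and turns the two lines about $y$ and $y'$. Differentiating the reflection law gives
$$\mathrm{II}\,w=\mu(w-a\xi),\qquad a=\langle\xi,w\rangle,\qquad 2\eta\mu=\frac1r+\frac1{r'}. \tag{2.2}$$
Thus $y'$ is the image of $y$ under the harmonic homology with axis $H_x$ and centre $x+\nu/\mu$; for $\mu=0$ this is $R_x$. If $x$ is fixed and $\xi,w,\mu$ vary subject to (2.2), then
$$(|w|^2-a^2)\,d\mu=2\mu a\langle d\xi,w\rangle. \tag{2.3}$$

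### 2.2. Commuting mirrors

The *vertex* $\Lambda(\Gamma)$ is the largest projective subspace over $\mathbb C$ contained in the generic tangent hyperplane. It is real, possibly empty, and of codimension at least 3. The mirror is a cone with this vertex.

Two distinct quadrics are *confocal* if they have the same vertex and their dual forms, on the hyperplanes containing it, lie in one pencil with $S$.

**Definition 2.2.** Two mirrors *commute* if they are confocal quadrics, or if the normal lines of one meet the vertex of the other.

No mirror commutes with itself. A *chain* $(\ell_0,x_1,\ell_1,\dots,x_k,\ell_k)$ consists of lines and real mirror points $x_j\in\ell_{j-1}$ with $\ell_j=R_{x_j}\ell_{j-1}$.

**Lemma 2.3.** *Let $(\ell,x,\ell',y,\ell'')$ be a chain whose mirrors commute. Then there is a chain from $\ell$ to $\ell''$ with reflection points $\hat y,\hat x$, on the mirrors of $y,x$ respectively, such that $R_{\hat x}R_{\hat y}=R_yR_x$. Any two adjacent points of the quadrilateral $x,y,\hat x,\hat y$ determine it by the same construction, and generate the same differential field.*

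*Proof.* Suppose that the normals at $y$ meet the vertex $\Lambda$ of the mirror of $x$. Infinitesimal rotations about codimension two subspaces containing $\Lambda$ are tangent to the mirror of $y$. So this mirror is a union of orbits of the group they generate. The orbits are spheres or parallel affine subspaces, and $R_x$ preserves each.

Put $\hat y=R_xy$ and $\hat x=\ell''\cap H_x$. The plane of $\ell',\ell''$ contains the normal at $y$, hence a point of $\Lambda$. So $\hat x$ lies on the same generator of the cone as $x$. Thus $R_{\hat x}=R_x$ and $R_{\hat y}=R_xR_yR_x$. Jets vary rationally along an orbit or a generator, and $\hat x,\hat y$ have rank $n$, so they are generic points of the same mirrors. The other order follows by reversing the chain.

For confocal quadrics this is the double reflection theorem (see [DR]). Work modulo the vertex. The homology with axis $H_x$ which preserves the quadric of $y$ has its centre on the normal at $x$. So it takes $y$ to a point $\hat y\in\ell$. Define $\hat x\in\ell''$ in the same way. The four tangent hyperplanes lie in one pencil, on which $S$ and the two dual forms are linearly dependent. Hence their angles satisfy $\varphi_x+\varphi_{\hat x}=\varphi_y+\varphi_{\hat y}$. This is the required identity, and it gives $R_{\hat y}\ell=R_{\hat x}\ell''$. ∎

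We call this operation an *exchange*, and $\hat y$ the *transport* of $y$ across $x$.

**Lemma 2.4.** *Let $x,y$ be independent generic points of mirrors $\Gamma',\Gamma$. If the Killing fields $R_x\,\partial_sR_x$ are tangent to $\Gamma$ at $y$, then the normals of $\Gamma$ meet $\Lambda(\Gamma')$.*

*Proof.* Let $h$ be the signed distance to $H_x$. The fields are multiples of $h\operatorname{grad}\partial_sh-\partial_sh\operatorname{grad}h$. Tangency means that $h$ and $\partial_sh$ are proportional on the normal line at $y$. So the point where $H_x$ meets this line does not depend on $x$. ∎

### 2.3. Reduction to chains

A *cancellation* deletes two equal consecutive reflection points. A chain is *reduced* if no sequence of exchanges produces a cancellation.

**Theorem 2.5.** *A chain with $L_k\subset L_0$ can be brought to the empty chain by exchanges and cancellations.*

*Proof of Theorem 0.1.* There are countably many local itineraries, so we fix one. A smooth function vanishing on a set is flat at the density points of that set. Hence in each case a counterexample gives a chain over $\mathbb C((u_1,\dots,u_{2n}))$ with $\ell_k=\ell_0$, in which some mirrors may be flat.

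Unfold the flat mirrors, and let $g$ be the product of their reflections. The unfolded chain ends at $g^{-1}\ell_0$, so Theorem 2.5 applies. Both moves preserve the end lines and the product of the reflections. Therefore $R_{x_k}\cdots R_{x_1}=g$ and $g\ell_0=\ell_0$. Since $\ell_0$ is generic, $g$ is the identity.

Let $v$ be the initial direction. For a closed trajectory of length $T$ starting at $x$, the product of the reflections takes $x+Tv$ to $x$, a contradiction. In case (ii) it takes $x_1+Tv$ to $x_k$, where $T$ is the length of the path from $x_1$ to $x_k$. So $k>1$ and this path is a segment of direction $v$, which contradicts transversality at $x_1$. ∎

### 2.4. Analysis near tangent lines

Near a tangent line $(\eta=0)$ which is not asymptotic, the map $(x,v)\mapsto\ell$ is a fold. The tangent lines form a smooth hypersurface $T$ in $\mathrm{Gr}$.

**(2.4)** A variation of $\ell$ is tangent to $T$ if and only if it displaces $x$ within $H_x$. So $x$ is the only point of $\ell$ whose pencil is tangent to $T$. The characteristic direction of $T$ is the rotation about $x$ towards $\nu$.

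Let $\tau$ be the involution of the fold, $\sigma$ the reflection $\eta\mapsto-\eta$, and $\delta=\sigma\tau$. Both involutions are trivial modulo $\eta$ and send $\eta$ to $-\eta+O(\eta^2)$. Therefore:

**(2.5)** The powers $\delta^t=\sum_j\binom tj(\delta-1)^j$ form a formal one-parameter group, polynomial in $t$ modulo each power of $\eta$. The sequence $\ell,x,\delta\ell,\delta x,\dots$ is a billiard trajectory. To first order $\delta$ shifts $x$ along a geodesic by $\pm2\eta/\mathrm{II}(\xi,\xi)$.

The equation $\eta=0$ defines a discrete valuation of $M_x$, trivial on $K_x$: the *tangency place* of $x$.

**(2.6)** If $x$ is transcendental, its tangency place is trivial on $L$. If a differential field $B$ is free from $M_x$ over $L$, the place extends trivially to $B$. The completion is then $\kappa((\theta))$ with $\tau\theta=-\theta$. Here $B\subset\kappa[[\zeta]]$ for $\zeta=\theta^2$, the derivation $\partial/\partial\zeta$ is one of $\partial_p,\partial_q$, and $B$ is free over $L$ from the completion of $M_x$.

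Indeed, if the place were nontrivial on $L$, then $T$ would lie in an algebraic hypersurface. By (2.4), $x$ would be a rational map of rank $n$ on it, so $x$ would be algebraic. The description of the completion is Taylor's formula at a fold. A relation over the completion reduces to one over the residue field, which gives the last assertion.

**Lemma 2.6.** *Let $y,z$ be mirror points in a field of Puiseux series at such a fold. Suppose that the valuation is trivial on $K_y$, and that $y,z$ have the same limit, which has rank $n$. Then $z$ lies on the Taylor series at $y$ of the hypersurface described by $y$.*

*Proof.* Let $G$ be the height of $z$ over this formal graph. It has positive valuation, and $dG$ is a combination of the $ds_j(z)$. There is a regular geometric derivation which kills $s(z)$ and sends a uniformizer to 1. It kills $G$, so $G=0$. ∎

## 3. Transcendental mirrors

### 3.1. Independence of mirror points

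**Proposition 3.1.** *Let $y_1,\dots,y_m$ be distinct real transcendental mirror points on $\ell$.*

*(i) The fields $M_{y_i}$ are regular and free over $L$.*

*(ii) A transcendental mirror point $z$ on $\ell$, real or not, which is algebraic over their compositum is one of the $y_i$.*

*Proof.* We use induction on $m$.

(i) Put $y=y_m$, $r=y_d$, and let $B$ be the algebraic closure of $LM_{y_1}\cdots M_{y_{m-1}}$. By induction $r$ is transcendental over $B$. Let $f\in B(r)$ be killed by the pencil derivations of $y$. Adding $r$ if necessary, we may assume that $f$ depends on $r$.

For $c\in\mathbb C$, implicit differentiation shows that the simple roots of $f=c$ satisfy (2.1). By (ii), all but finitely many of these roots lie in $\bar L$. So $f\in\bar L(r)$ by interpolation. On $\bar L(r)$ the pencil derivations span all derivations over $\mathbb C(y)$. Hence $f$ is an algebraic function of $y$ which is rational on a generic line, and $f\in\mathbb C(y)$ by Bertini's theorem.

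A field stable under a family of derivations is linearly disjoint from their constants over its own constants. So $B(r)$ and $K_y$ are linearly disjoint over $\mathbb C(y)$. Hence $B$ and $M_y$ are linearly disjoint over $L$.

(ii) Put $y=y_m$ and assume $z\ne y$. For $m=1$ the coordinates of $z$ are algebraic over $K_y(q)$, and Lemma 2.1 gives a contradiction.

Let $m\ge2$ and $B=M_{y_1}\cdots M_{y_{m-1}}$. Expand at the tangency place of $y$, and put $y'=\tau y$. By (i) for two points and (2.6), the fields $B,M_y,M_{y'}$ are free over $L$. In particular $z\neq y'$.

If $z$ is a Laurent series in $\zeta$, it is fixed by $\tau$. Then it is algebraic over both $BM_y$ and $BM_{y'}$, hence over $B$, and induction applies.

Otherwise choose a projective chart in which $z$ has a finite limit. Write $z_d=r_0+\dots+r_a\zeta^a+\dots$, where $a$ is the first non-integer exponent. The coefficient of $\zeta^{a-1}$ in (2.1) gives $\partial_q\zeta=r_0\partial_p\zeta$. By (2.4), $z$ has the same limit as $y$. By Lemma 2.6 it is one of the two nearby intersection points $y,y'$, a contradiction. ∎

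The next two arguments are standard in model theory.

**Proposition 3.2.** *Let $B\supset L$ be a differential field. If distinct real mirror points $y_i$ on $\ell$ are transcendental over $B$, then $\bar B$ and the $M_{y_i}$ are linearly disjoint over $L$.*

*Proof.* Take infinitely many copies of $\bar BM_{y_1}\cdots M_{y_m}$, free over $\bar B$. All the copies of the points are distinct. By Proposition 3.1 the copies of $M_{y_1}\cdots M_{y_m}$ are free over $L$. If a finite tuple from $B$ depended on one copy, it would depend on each. Its transcendence degree would then drop with every further copy, which is absurd. Freeness and regularity give linear disjointness. ∎

**Corollary 3.3.** *Let $B$ be a differential field containing two lines, and $B_0$ the differential field they generate. Let $y,y'$ be real mirror points on these lines, both transcendental over $B$, with $y'$ algebraic over $BM_y$. Then $B_0M_y=B_0M_{y'}$.*

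*Proof.* By Proposition 3.2, $y$ is also algebraic over $BM_{y'}$. Amalgamate two copies of $\overline{BM_y}$ freely over $B_0M_y$. The point $y$ stays transcendental over the two copies of $B$. So the two copies of $y'$ are transcendental over them, and dependent. By Proposition 3.2 they coincide. This holds in every such amalgam, so $y'\in B_0M_y$. The other inclusion is symmetric. ∎

### 3.2. Passing through a reflection

Consider differential fields $L\subset A_0\subset A=A_0M_z$, where $z$ is a real mirror point on some line of $A_0$, transcendental over $A_0$. Let $\ell^+$ be obtained from $\ell$ by $t$ reflections in a mirror $\Gamma'$, without cancellations, with $t=1$ unless $\Gamma'$ is a quadric. Assume that the first reflection point is not in $A$, and is transcendental over $A$ if $\Gamma'$ is transcendental. Let $x$ be the last reflection point.

**Proposition 3.4.** *If a real mirror point $y$ on $\ell^+$ is algebraic over $AM_x$ but not over $A_0M_x$, then its mirror $\Gamma$ commutes with $\Gamma'$.*

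*Proof.* **Step 1.** Replace the first reflection point by a different conjugate $x'$ over $A$; in the transcendental case take a free copy. Let $y'$ be a corresponding conjugate of $y$, and put $Y=M_xM_{x'}$. By Proposition 3.2, each of $y,y'$ is interalgebraic with $z$ over $A_0Y$. Corollary 3.3 gives
$$E:=YM_y=YM_{y'}.$$
Moreover $M_y$ is linearly disjoint from $Y$ over $L^+$, and $M_xM_y$ is the fraction field of $K_x\otimes_{\mathbb C}K_y$.

**Step 2.** We claim:

**(3.1)** Any $\mathbb C$-derivation which agrees on $K_y$ with a geometric one does so on $K_{y'}$.

If $\Gamma'$ is algebraic this is clear, since $E$ is algebraic over $M_y$. Let $\Gamma'$ be transcendental.

Let $\mathcal N$ be the module of Kähler differentials of $K_x$ over $\mathbb C(s)$, and adjoin its symmetric algebra to our fields. The universal derivation is the generic infinitesimal deformation of $\Gamma'$ within its class. Its normal velocity $f$ is nonzero. Correct it by a geometric derivation so that it kills $L$, and extend it to a derivation $\mathfrak d$ killing $\overline{AM_{x'}}$. Then $\mathfrak d$ commutes with $\partial_p,\partial_q$. By the first variation of the generating function (compare [Pe]), it moves $\ell^+$ by the Hamiltonian field of $h=\pm2\eta f$.

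The derivation $\mathfrak d$ deforms $\Gamma$ with some normal velocity $g$. Its coefficients lie in $E\cap\overline{AM_x}=M_xM_y$. Applying $\mathfrak d$ to $\langle\nu_y,dy\rangle=0$ shows that the pencil derivations of $y$ kill $g$. These derivations span the $\partial_{s(x)}$, for which $K_x\otimes K_y$ has no proper nonzero stable ideals. Hence
$$g=\sum c_ig_i,$$
where the $c_i\in\mathcal N$ are constants for the geometric derivations and the $g_i\in K_y$ are linearly independent over $\mathbb C$. We show that $g=0$.

Take the tangency place of $y$, trivial on $Y$. It is nontrivial on $M_{x'}M_{y'}$: otherwise stability under $\partial/\partial\zeta$ would put this field, and then all of $E$, in $\kappa((\zeta))$. So $\mathfrak d$ kills a nonzero element of positive valuation. Therefore $\mathfrak d$ preserves the tangency divisor. That is, the displacement of a tangent line normal to $\Gamma$ equals $g$. By (2.4) this says, in the residue field,
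$$\nabla h=c\,g. \tag{3.2}$$
Here $\nabla$ is the derivative along geodesics of $\Gamma$, and $c\ne0$ belongs to the residue field $\kappa_y$ of $M_y$.

On the residue field of $M_xM_y$ take the tangency place of $x$, trivial on $\kappa_y$, with parameter $\zeta'=\theta'^2$. The geometric derivations of $\kappa_y$ commute with the fold involution. Such a derivation $\partial$ preserves the valuation ring and its ideal precisely when $\partial\zeta'$ has zero residue; call it *tangent* in that case.

Now $h$ has order one and $g$ is integral. By (3.2), $\nabla$ is tangent, and then $g$ has zero residue.

The tangent derivations move $y$ in all directions of $\Gamma$. Indeed, if some $\partial_\xi$ (a turn of the tangent line about $y$) is not tangent, it can be used to correct each $\partial_{s(y)}$. Otherwise $\nabla$ and the $[\partial_\xi,\nabla]$ suffice. So $\sum c_i\,\partial_s^\alpha g_i$ has zero residue for all $\alpha$. By the Wronskian criterion all $c_i$ vanish, and $g=0$.

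Thus every deformation of $M_x$ over $L$ extends to one which kills $M_{x'}M_{y'}$ and is geometric on $K_y$. The same holds with primes exchanged. Given a derivation as in (3.1), subtract a geometric derivation and two such deformations so that it kills $Y$. It is still geometric on $K_y$, and it fixes $\ell^+$, so it kills $E$. This proves (3.1).

By (3.1), the derivations over $K_y$ move $y'$ only within $H_{y'}$. So the coordinates of $y'$ are dependent over $K_y$, and Lemma 2.1 gives:

**(3.3)** The pencil derivations of $y$ have rank less than $n$ on $y'$.

**Step 3.** Complete $M_xM_y$ along a component of $\{y\in H_x\}$, that is, along $\eta=0$. The valuation is trivial on $K_x$ and $K_y$, and the limit of $y$ is a generic point of $H_x$. In the limit $\ell^+$ is still transversal to $\Gamma$, since otherwise (2.4) would give $y=x$. So $\tau$ fixes $M_y$. The field $E$ embeds in this completion, with $y'$ on $\delta^{2t}\ell^+$.

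By (3.3), some pencil derivation $\partial$ of $y$ kills $y'$. Normalize it to be regular and nonzero in the limit. The limit of the variation of $\delta^{2t}\ell^+$ under $\partial$ is
$$J+c\,(\partial\eta)J_x,\qquad c\neq0.$$
Here $J$ is a rotation about $y$ within $H_x$, and $J_x$ is the rotation about $x$ towards $\nu$. If $\partial\eta$ has nonzero limit, this variation can fix only $x$. Otherwise it equals $J\ne0$ and fixes only $y$. So the limit of $y'$ is $x$ or $y$.

In the first case Lemma 2.6 puts $M_{y'}$, and hence $y$, in the completion of $M_x$. This is impossible, since the distance from $x$ to $y$ has transcendental residue. In the second case Lemma 2.6 gives $y'=\delta^{2t}y$.

Property (3.1) is preserved by automorphisms and is transitive. So (3.3) holds for all $\delta^{2tj}y$, $j\ge1$. By the polynomial dependence in (2.5) it holds for $y_1=\delta y$. This is a mirror point on the line reflected from $\ell^+$ at $x$.

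**Step 4.** Some variation $\partial$ fixes $y$ and $y_1$ and moves $x$ by $w\ne0$. So (2.2) holds.

Suppose $\mu a\ne0$. Since $\xi$ is generic, $\mathrm{II}-\mu$ is invertible. So $\mu$ and, after scaling, $w$ are algebraic over $M_x$, while $r$ is transcendental over $M_x$. From $\partial r=a=-\partial r'$ we get
$$\partial(\eta\mu)=a\eta\mu\,(2\eta\mu-2/r).$$
On the other hand, $\eta\mu$ is a function of $(x,v)$, and $\partial v=(w-av)/r$. By (2.3) the coefficient of $1/r$ in $\partial(\eta\mu)$ is $-a\eta\mu+2a\eta\mu$. Hence $3a\eta\mu=0$, a contradiction.

So $\mu a=0$, and $\mu$ is an eigenvalue of $\mathrm{II}$. Thus $y_1=\phi_xy$, where the homology $\phi_x$ depends only on $x$. Since $dy_1$ has rank $n$, the vector fields $\phi_x^{-1}\partial_s\phi_x$ are tangent to $\Gamma$ at $y$. If $\mu=0$, Lemma 2.4 applies.

If $\mu\neq0$, then $w\perp\xi$, so $\mu$ is a multiple eigenvalue. By the Codazzi equations the centre $o=x+\nu/\mu$ is stationary along its eigenspace, while the axis moves. The corresponding vector fields are nonzero and radial from $o$. So $o\in H_y$, and the normal at $x$ meets $\Lambda(\Gamma)$. ∎

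## 4. Algebraic caustics

### 4.1. Polynomial integrals

Fix a mirror $\Gamma'$ with generic point $x$. Restrict a form $F$ on $\mathrm{Gr}$ to the lines through $x$:
$$F(x,\xi+\eta\nu)=F_0+F_1\eta+F_2\eta^2+\cdots.$$
With $\nabla$ now the derivative along geodesics of $\Gamma'$,
$$\nabla F_0=\mathrm{II}\cdot F_1. \tag{4.1}$$

A form $P\ne0$ is an *integral* if $P(x,R_xv)=P(x,v)$; then $\nabla P_0=0$. If the two sides are merely proportional, $P^2$ is an integral. We say that $F$ *has a crossing* if $F_0$ has a zero which is not an asymptotic direction.

For an algebraic mirror $\Gamma$, let $F_\Gamma$ define the hypersurface $\operatorname{Tan}\Gamma$ of its tangent lines. We call a hypersurface in $\mathrm{Gr}$ *coisotropic* if it is of this kind, or consists of the lines meeting a variety of codimension two. In both cases its characteristic direction is a rotation about a point of the variety.

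**Lemma 4.1.** *Let $P$ be an integral, and let $\ell$ be a non-asymptotic tangent line at a smooth point of $\Gamma'$ with non-null tangent hyperplane. Then every formal branch of $\{P=0\}$ at $\ell$ is preserved by $\delta^t$ and by reflection.*

*Proof.* The group $\delta^t$ fixes $P$, and (2.5) shows that it fixes each prime factor. The pullback of a branch is $\tau$-invariant, hence also $\sigma$-invariant. ∎

The point of tangency may be at infinity. Since $\delta^t$ moves it along $\ell$, we also get:

**(4.2)** Let $\Gamma'$ be a quadric and $P$ an integral with $P_0\neq0$. If $P$ vanishes on all lines tangent to $\Gamma'$ at the points of a hypersurface $Z\subset\Gamma'$, then the tangent hyperplanes along $Z$ are null.

The next lemma is a form of the classical theorem of Berwald (see [NP]).

**Lemma 4.2.** *If $\operatorname{rank}\mathrm{II}\ge2$ and $\mathrm{II}$ divides $\nabla\mathrm{II}$, then $\Gamma'$ is a quadric.*

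*Proof.* The asymptotic cone is invariant under the geodesic flow, so asymptotic lines lie in $\Gamma'$. A generic three-dimensional section through $x$ is therefore doubly ruled, hence a quadric. Write $\Gamma'$ as $z=f_2+f_3+\cdots$. On these sections $z=f_2+\lambda z+\beta z^2$, where $\lambda=f_3/f_2$ is linear and $\beta=(f_4-\lambda f_3)/f_2^2$ is constant. So the same is true on $\Gamma'$. ∎

**Lemma 4.3.** *Let $F_\Gamma$ divide an integral $P$.*

*(i) If $\Gamma,\Gamma'$ have a common vertex of codimension 3, they are equal or confocal quadrics.*

*(ii) If $\operatorname{rank}\mathrm{II}=1$, $P_0\ne0$, and $F_\Gamma$ has no crossing, then they have such a vertex.*

*Proof.* (i) Projection from the vertex gives a billiard in the Euclidean plane or on the sphere. Keep the factors of $P$ which depend only on the projected line, multiply by the conjugate, and square. We get a real integral of this billiard, of degree $2m$, again denoted $P$. The function $P/S^m$ is non-constant, but equals a constant $c$ on the tangent lines of $\Gamma'$. So $\Gamma'$ is algebraic, and it is a conic by Theorem 1.1.

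Dividing $P-cS^m$ by $F_{\Gamma'}$ and repeating, we see:

**(4.3)** An integral of even degree of a conic is a polynomial in $S$ and $F_{\Gamma'}$.

Hence $F_\Gamma$ belongs to their pencil.

(ii) Now $\Gamma'$ is the envelope of a one-parameter family of hyperplanes $H_t$, touching it along subspaces $\Pi_t$ of codimension two. Roll $H_t$ along $\Gamma'$. Geodesics develop into lines, so the restriction of $P$ to the lines of $H_t$ does not depend on $t$. Neither does the zero set of its factor $F_\Gamma$.

As there is no crossing, this zero set consists of the lines meeting a hypersurface of $\Pi_t$. That hypersurface lies in every $\Pi_t$. So it is a subspace $\Lambda$ of codimension 3, and rolling leaves it fixed in space.

Take a generic $y\in\Gamma$ lying in $H_t$. All lines through $y$ in $H_y\cap H_t$ meet $\Lambda$. So $H_y\supset\Lambda$. ∎

For algebraic $\Gamma'$ we define a locally finite graph. Its nodes are the irreducible hypersurfaces $\{F=0\}\subset\mathrm{Gr}$. Each component of $F(x,\cdot)=0$ other than $\{\eta=0\}$ gives an edge, leading to the hypersurface which contains the reflected lines. The product of the forms in a finite connected component is an integral, after squaring if necessary.

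**Lemma 4.4.** *If $\Gamma'$ is algebraic and not a quadric, the component of $\operatorname{Tan}\Gamma'$ is infinite.*

*Proof.* Otherwise there is an integral $P=P_2\eta^2+O(\eta^4)$ with $P_2\ne0$. The values of $\eta$ at the ends of a short chord of length $\varepsilon$ have ratio $1+\varepsilon\nabla\mathrm{II}/(3\,\mathrm{II})+O(\varepsilon^2)$. Hence $\nabla(P_2^3\,\mathrm{II}^2)=0$, and each factor of $\mathrm{II}$ divides its own derivative. By Lemma 4.2, $\operatorname{rank}\mathrm{II}=1$.

Use the notation of the previous proof. If $H_{t'}\cap\Pi_t$ does not depend on $t'$, it is a vertex of codimension 3, and Lemma 4.3(i) applies. Otherwise a generic $x\in\Pi_t$ lies in some $H_{t'}\not\supset\Pi_t$, with $(t,t')$ generic. The lines in hyperplanes close to $H_{t'}$ form a branch of $\{P=0\}$ through a non-asymptotic tangent line at $x$. By Lemma 4.1, rotation about $x$ towards $\nu$ is tangent to this branch. By (2.4), $H_t\perp H_{t'}$. Letting $t'\to t$ makes $H_t$ null, a contradiction. ∎

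### 4.2. Reflection of a tangent cone

**Lemma 4.5.** *Let $\Gamma\neq\Gamma'$ be an algebraic mirror. Let $C$ be a component of the cone $F_\Gamma(x,\cdot)=0$ over $\bar K_x$ whose reflected lines lie in a coisotropic hypersurface. Then one of the following holds.*

*(a) The mirrors commute.*

*(b) The normals to $\Gamma$ at its points of contact with $C$ lie in an eigenspace of $\mathrm{II}$ with nonzero eigenvalue.*

*(c) $\operatorname{rank}\mathrm{II}=1$, and $C$ is a hyperplane containing $\ker\mathrm{II}$.*

*If (b) holds for all components, the mirrors commute.*

*Proof.* Let $v\in C$ be generic, $y$ the point of tangency, and $N$ the normal of $H=H_y$. Reflection is symplectic, so it matches the characteristic directions of the two hypersurfaces. Thus (2.2) holds with $w-av=N$. Here $|w|^2-a^2=|N|^2\ne0$, and $\langle d\xi,w\rangle=\langle dv,N\rangle=0$ along $C$. By (2.3), $\mu$ is constant on $C$.

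*Case $\mu=0$.* The vector $w\in\ker\mathrm{II}$ is transversal to $H$. So moving $x$ along a fibre of the Gauss map keeps $R_x$ fixed and lets $y$ sweep out $\Gamma$. Hence $R_x\Gamma$ is the variety defining the second hypersurface, independently of $x$. Lemma 2.4 gives (a).

*Case $\mu\neq0$, $a=0$.* This is (b).

*Case $\mu a\neq0$.* The operator $\mathrm{II}-\mu$ is invertible. Otherwise $C$ would be a hyperplane normal to an eigenvector, forcing $a=0$. Put $B=\mu(\mathrm{II}-\mu)^{-1}$, extended by $B\nu=0$, and $A=1+B$. By (2.2), $C\subset\{\langle Av,v\rangle=0\}$, and $\ker A=\ker\mathrm{II}$. For $\operatorname{rank}\mathrm{II}=1$ this gives (c).

Let $\operatorname{rank}\mathrm{II}\ge2$. Then $C$ is this whole quadratic cone, which is normal. Write $y=x-v/\rho(v)$. The pencil of $y$ is tangent to $\operatorname{Tan}\Gamma$, so on $C$
$$\langle(\partial_uA)v,v\rangle+2\rho\langle Av,u\rangle=0\qquad\text{for all }u\in T_x\Gamma'.$$
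Thus $\rho$ is regular outside $\ker A$. Being homogeneous of degree one, it is linear. Therefore
$$\partial_uA=-\rho\otimes Au-Au\otimes\rho+\alpha(u)A.$$
Evaluating at $(\nu,\nu)$ gives $\alpha=0$. On $T_x\Gamma'$ we have $\mathrm{II}/\mu=1+B^{-1}=B^{-1}A$. So the covariant derivative of $\mathrm{II}/\mu$ along $u$ is the symmetrized product of $B^{-1}\rho$ and $\mathrm{II}u/\mu$. By Lemma 4.2, $\Gamma'$ is a quadric.

Let $Q'^*$ be its dual form. The hyperplane $H$ contains $x$ and $\ker\mathrm{II}$, hence the vertex. The tangential part of $N$ is $\mathrm{II}w/\mu$, and $|N|^2=\mathrm{II}(w,w)/\mu$. So $\lambda=Q'^*(H)/S(H)$ is constant along $C$.

The dual variety $\Gamma^*$ has dimension $\operatorname{rank}\mathrm{II}\geq 2$. At a generic $H\in\Gamma^*$, the covector $d\lambda$ is proportional to the covector defined by each $x$ in a component of $H\cap\Gamma'$. If $d\lambda\neq0$, that component is linear. Then $H$ is tangent to $\Gamma'$ and $\lambda=0$ identically, which is absurd. So $\lambda$ is constant, $\Gamma^*$ is the quadric $Q'^*=\lambda S$, and (a) holds.

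Finally, suppose that (b) holds for all components. Since $x\notin\Gamma$, the section $\{H\ni x\}$ of $\Gamma^*$ is reduced. The linear form $\langle N,\nu\rangle$ vanishes on it. So $\langle N,\nu\rangle/H(x)$ has no poles on the normalization of $\Gamma^*$, and is constant. This means that a point of the normal at $x$ lies in every $H$. ∎

### 4.3. Mirrors other than quadrics

**Proposition 4.6.** *Let $\Gamma'$ not be a quadric. Let $F,G$ be real square-free forms with $F_0\ne0$ and*
$$F(x,R_xv)=c(x)\,G(x,v), \tag{4.4}$$
*and let all components of $F$ be coisotropic. Then every mirror $\Gamma$ with $F_\Gamma\mid F$ commutes with $\Gamma'$.*

*Proof.* The greatest common divisor of $F,G$ is an integral, after squaring.

Suppose first that $F_\Gamma$ divides it. Then Lemma 4.5 applies to all components of the cone. If the mirrors did not commute, some component would satisfy (c). Those satisfying (b) would then also be hyperplanes containing $\ker\mathrm{II}$. So $F_\Gamma$ would have no crossing, and Lemma 4.3 would make $\Gamma'$ a quadric.

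It remains to cancel the common divisor and show that (4.4) is impossible for coprime $F,G$ with $F_\Gamma\mid F$. The form $P=FG$ is an integral. By Lemma 4.1 a crossing of $F$ would give a common factor, so there is none. By Lemma 4.3, $\operatorname{rank}\mathrm{II}\ge2$.

The factors of $F_0$ divide $\mathrm{II}$, and their zero sets are invariant under the geodesic flow. By Lemma 4.2 they do not exhaust $\mathrm{II}$. Hence $\mathrm{II}=\beta\beta'$, with independent real linear forms $\beta,\beta'$, and $F_0$ is a multiple of $\beta^m$, where $m=\deg F$. From $F_0=cG_0$, $F_1=-cG_1$ and (4.1),
$$2\,\mathrm{II}\cdot F_1=(\nabla\log c)\,F_0.$$
So $dc$ is a multiple of $\beta'$.

Next, $\pm P_0=\langle K,\xi\rangle^{2m}$, where $K$ is a real Killing field of $\Gamma'$. Take a real line $x(t)$ in $\Gamma'$ whose direction satisfies $\beta=0\ne\beta'$. The flow of $K$ carries it to lines of the same kind. So $K(x(t))=K_0+tK_1$. The vectors $K_0,K_1$ are independent, because $\langle K_1,\nu\rangle=\mathrm{II}(\dot x,K_0)\neq0$.

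Now $F(x(t),K)$ and $G(x(t),K)$ are real polynomials in $t$ of degree at most $2m$. Their product is $\pm|K_0+tK_1|^{4m}$, a power of an irreducible real quadratic. So they are proportional, and $c$ is constant along the line. Hence $dc=0$.

Put $\phi=F/G$. Then $\tau\phi=\phi$ and $\sigma\phi=c^2/\phi$, so $\delta^2\phi=\phi$. By (2.5), $\delta\phi=\phi$. Thus $\phi^2=c^2$, a contradiction. ∎

### 4.4. Quadrics

In this subsection $\Gamma'=\{Q'=0\}$ is a quadric.

**Proposition 4.7.** *If $\Gamma\ne\Gamma'$ and the component of $\operatorname{Tan}\Gamma$ in the graph is finite, then the mirrors commute.*

*Proof.* Let $P$ be the integral of this component. The node $\operatorname{Tan}\Gamma'$ is isolated, so $P_0\ne0$. By Lemma 4.3 we may exclude a common vertex of codimension 3.

A generic tangent hyperplane $H$ of $\Gamma$ then cuts $\Gamma'$ in a reduced irreducible quadric. Indeed, the only remaining alternative is that $\operatorname{rank}\mathrm{II}=2$ and $H$ touches $\Gamma'$, and this contradicts (4.2). So all components of the cone $F_\Gamma(x,\cdot)=0$ are conjugate over $K_x$, and case (c) of Lemma 4.5 does not occur. If $F_\Gamma$ has a crossing, Lemmas 4.1 and 4.5 finish the proof.

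Assume that it has none. Then $\operatorname{rank}\mathrm{II}\ge2$, by Lemma 4.3. Since $\Gamma'$ has degree two, Lemma 4.1 shows that all edges at a node with a crossing are loops. So $P$ has no crossing either.

*We show that $\Gamma$ is a quadric.* For generic $y\in\Gamma$, consider the lines through $y$ in $H_y$ which are tangent to $\Gamma'$. They form a quadratic cone of rank at least 2. Suppose that the lines of one component do not lie in $\Gamma$. As $y$ varies they form a family of dimension $2n-2$.

The lines which lie in $\Gamma'$ or meet its vertex form smaller families. As there is no crossing, our family consists of all tangent lines at the points $z$ of a hypersurface of $\Gamma'$. For fixed $z$ the points $y$ fill a hypersurface in $H_z$, transversal to the lines $zy$. So $H_y=H_z$. This hyperplane is null by (4.2), a contradiction.

So all these lines lie in $\Gamma$. By Lemma 4.2, $\Gamma$ is a quadric, and all its lines touch $\Gamma'$. The intersection $\Gamma\cap\Gamma'$ is therefore twice a hyperplane section, and $\Gamma$ has an equation $Q=Q'-\pi^2$ with $\pi$ linear.

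By (4.2), the tangent hyperplanes of $\Gamma'$ along $\{\pi=0\}$ are null. So $\pi$ vanishes on the vertex of $\Gamma'$, and we work modulo this vertex. The form $Q$ is non-degenerate, since otherwise $\Gamma$ would be the envelope of those null hyperplanes. Let $o$ be the pole of $\pi$. Since $S$ vanishes on $\{Q'^*=o=0\}$,
$$Q^*=Q'^*+\beta o^2,\qquad S=\alpha Q'^*+o\,o',\qquad \alpha\beta\ne0,$$
where $o'$ is another real point. If $o'=o$, the quadrics are confocal.

Otherwise the second equation shows that all normals of $\Gamma'$ meet the line $oo'$. This line is not contained in $\Gamma'$, for its polar pencil would be a real pencil of null hyperplanes. So a generic plane through it cuts $\Gamma'$ and $\Gamma$ in smooth conics, and is invariant under the billiard.

The displayed identities persist in this plane. Since $P$ has no crossing, it does not vanish identically there. By (4.3), $o^2$ is a combination of $oo'$ and the rank three form $Q'^*$. This is impossible. ∎

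Write $a\equiv b$ in a field if $ab$ is a nonzero square in it. For an algebraic mirror $\Gamma$, let $\Delta_\Gamma(\ell)\in L$ be the discriminant of $\ell\cap\Gamma$. Modulo 2, its divisor is $\operatorname{Tan}\Gamma$ plus hypersurfaces of lines meeting the singular locus.

For the quadric $\Gamma'$, the maps $\tau$ and $\delta$ are automorphisms of $M_x$, and $\tau$ generates its Galois group over $L$.

**Proposition 4.8.** *Let $f\in L$ and $t\ge1$. The norm $\delta^tf\cdot\delta^{-t}f$ is not equivalent in $L$ to a nonempty product of discriminants of distinct quadric mirrors other than $\Gamma'$.*

*Proof.* Suppose it is. For each quadric $Q$ in the product, the divisor $\operatorname{Tan}Q$ splits in $M_x$ into $C_Q$ and $\tau C_Q$. So the tangent cone from $x$ to $Q$ splits over $K_x$. Hence the form $Q$ has rank 3 and is a square on $\Gamma'$, that is, $Q'=Q-\pi^2$. Fix one $C=C_Q$. We shall use the following parity count.

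**(4.5)** Suppose that all $\delta^jC$ are prime divisors, unramified over $\mathrm{Gr}$. Then for some $j\ne0$, $\delta^jC$ is one of the divisors $C_Q,\tau C_Q$.

This is clear if the orbit is finite. If it is infinite, $f$ has nonzero order on only finitely many of its members. So the orders of the norm along the orbit have an even sum.

*Case 1: $Q'$ has rank 4.* Let $a,b$ be the parameters of its two rulings, normalized so that the locus of contact with $Q$ is $\{a=b\}$. On chords $(x,x')$, the divisor $C$ is $\{a(x)=b(x')\}$.

Near a generic contact point put $e=x'-x$. By (2.5), $\delta$ acts to first order as $(x,e)\mapsto(x+e,e)$, up to the sign of $e$. So the iterates of $C$, and $\tau C$, have linearized equations
$$a-b+(j\,da-(j+1)\,db)(e)=0,\qquad a-b+da(e)=0.$$
These are all distinct. Each iterate contains the tangent lines along the whole contact locus, and that locus determines $Q$. This contradicts (4.5).

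*Case 2: $Q'$ has rank 3.* Then $\Gamma'$ and the quadrics in the product project to conics, each $Q$ being bitangent to $\Gamma'$. Parametrize chords by $(u,u')\in\mathbb P^1\times\mathbb P^1$. The $C_Q$ and $\tau C_Q$ are curves of bidegree $(1,1)$, not symmetric. Each meets the diagonal at its pair of contact points, which is real.

Put $I=F_{\Gamma'}/S$. If $I$ is constant on $C$, then $\delta$ permutes $C$ and $\tau C$. Then the norm has even order along $C$, a contradiction.

Otherwise let $E$ be the generic fibre of $I$, a curve of bidegree $(2,2)$. The base points of the pencil are the diagonal points where $\Gamma'$ has a null tangent. The curve $E$ is smooth, except that it is singular at both base points for a circle, and at the point at infinity for a parabola. As in Poncelet's theorem, $\delta$ translates its smooth part by an element $p\in\operatorname{Pic}^0E$. By (2.5), $p$ has infinite order.

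The curve $C$ defines a closed point of $E$ of degree 2 or 4. Points of $E$ lying over a null tangent have degree 1. So (4.5) applies, and $C'=\delta^jC$ is another of our $(1,1)$-curves for some $j\ne0$.

Suppose that neither $C$ nor $C'$ passes through a singular point of $E$. They cut linearly equivalent divisors on $E$. The smooth base points are fixed by $\tau$, so their differences are 2-torsion. Hence $p$ is torsion, a contradiction.

On a circle, a curve through one singular point passes through both, and then $I$ is constant on it. There remains the parabola $(u,u^2/2)$, with one of $C,C'$ given by $u'=\alpha u+\beta$. The reflection law reads
$$\frac1{u'-u}+\frac1{u'-u''}=\frac{u'}{1+u'^2},$$
so $u''=u'^2/u+O(1/u)$. The other curve is thus $u'=\alpha u+\alpha^{\pm j}\beta$. If $\alpha\neq1$, the second contact point is finite and real, so it is fixed by $\delta$ and lies on both curves. In either case $C'=C$, and $p$ is torsion again. ∎

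## 5. Reduced chains

### 5.1. The inductive statement

Consider a reduced chain of length $k$, and let $\Omega$ be the differential field it generates. Fix a finite set $\mathfrak M$ of algebraic mirrors which includes those of the chain. Let $\Sigma_j$ be the field generated over $L_j$ by all points of $\ell_j$ on these mirrors.

A reflection point is *terminal* if its mirror commutes with those of all later points. We then also call its mirror, and its transport to $\ell_k$, terminal. *Initial* is defined by reversing the chain. A mirror is *central* if it commutes with all mirrors of the chain.

**Proposition 5.1.**

**(T)** *A real transcendental mirror point on $\ell_k$ which is algebraic over $\Omega$ becomes the last reflection point after suitable exchanges.*

**(Q)** *A nonzero element of $L_k$ which is a square in $\Omega$ is equivalent in $L_k$ to a product of discriminants of terminal quadrics.*

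**(A)** *Let $b=\prod\Delta_\Gamma(\ell_k)$, over distinct $\Gamma\in\mathfrak M$. If $b\equiv f$ in $\Omega$ with $f\in L_0$, then each of these $\Gamma$ is central or is a terminal quadric.*

**(G)** *For each $\Gamma\in\mathfrak M$ take the set of its non-initial points on $\ell_0$ and the set of its non-terminal points on $\ell_k$; identify the two by transport if $\Gamma$ is central. The Galois group of $\Omega\Sigma_0\Sigma_k$ over $\Omega$ is the product of the symmetric groups of these sets.*

For $k=0$ only (G) needs comment. The monodromy of an irreducible hypersurface is the full symmetric group, and inertia along $\operatorname{Tan}\Gamma$ is a transposition affecting $\Gamma$ alone.

Assume all four statements for shorter chains, in both directions. Together with Proposition 3.2 they give:

**(5.1)** Adjoining the next reflection point to a proper subchain, on either side, is of one of two types. For a transcendental mirror it is a free regular extension. For a mirror of degree $e$ it adjoins one of $e$ or $e-1$ points permuted by the full symmetric group. Such a step has no intermediate fields, and if it is quadratic it adjoins $\sqrt{\Delta_\Gamma}$.

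Let $\Gamma'$ be the last mirror. If it is algebraic, use exchanges to make the final block of reflections in $\Gamma'$ as long as possible, say of length $t$. Then $\Gamma'$ is not terminal in the preceding part. If $\Gamma'$ is transcendental, put $t=1$.

We use the following notation: $Y$ is the field of the final block, $\Omega'$ is that of the preceding part, $L=L_{k-t}$, $x=x_k$, and $\Omega^-$ is the field of the chain with $x_1$ removed.

*Proof of (T).* Let $y$ be the point. If it is algebraic over $\Omega^-$, use induction. Otherwise $x_1$ is transcendental. For $k=1$ use Proposition 3.1.

For $k\geq2$, apply Proposition 3.4 with $z=x_1$: to the final block if $\Gamma'$ is a quadric, and to the last reflection otherwise. So $y$ can be transported across $x$. The transport $\hat y\neq x$ is algebraic over $\Omega$. By Proposition 3.2 it is algebraic over the field of the first $k-1$ reflections. Induction and one more exchange conclude the proof. ∎

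*Proof of (Q).* If the element $f$ is a square in $\Omega^-$, use induction. Otherwise $x_1$ is quadratic over $\Omega^-$, and $f\equiv\Delta_\Gamma(\ell_1)$ in $\Omega^-$, where $\Gamma$ is the mirror of $x_1$. Apply (A) to the reversed shorter chain. As $x_1\notin\Omega^-$, the mirror $\Gamma$ is not an initial quadric of that chain, so it is central for it. Hence $\Gamma$ has degree two and is terminal. Then $f\Delta_\Gamma(\ell_k)$ is a square in $\Omega^-$, and induction applies. ∎

### 5.2. Descent to the final block

**Lemma 5.2.** *Under the hypothesis of (A), $b\equiv f'$ in $Y$ for some $f'\in L$. Moreover, a nonzero element of $\Omega'$ which is a square in $\Omega$ is equivalent in $\Omega'$ to 1 or, if $\Gamma'$ is a quadric, to $\Delta_{\Gamma'}$.*

*Proof.* *Let $\Gamma'$ be transcendental.* Then $Y/L$ is regular and free from $\Omega'$. So $\sqrt b\in\bar LY$, and both assertions follow.

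*Let $\Gamma'$ be a quadric.* Then $Y=L(\sqrt{\Delta_{\Gamma'}})$, and the norm of $b$ is a square in $\Omega'$. By (Q) and Proposition 4.8 it is a square in $L$. By Hilbert's Theorem 90, $b$ is equivalent to an element of $L$.

*Let $\Gamma'$ have degree at least 3.* Let $E_j$ be the field of the last $j$ reflections before the block, and $Y_i$ that of the first $i$ reflections in it, with $E_0=Y_0=L$. By (Q), $Y/L$ has no quadratic subextension. We prove two statements for all $i$, by induction on $j$.

1. If $a\in E_j$, $c\in Y_i$ and $a\equiv c$ in $E_jY_i$, then $c$ is equivalent in $Y_i$ to an element of $L$.
2. An element of $E_j$ which is a square in $E_jY_i$ is a square in $E_j$.

The first implies the second. Indeed, an element which first becomes a square at step $i$ is equivalent to the discriminant of that step. By statement 1, that discriminant would give a quadratic subextension of $Y/L$.

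For statement 1, put $E=E_{j-1}$ and $E'=EY_i$, and let $z$ be the reflection point adjoined to $E$. It suffices to show that $a$ is equivalent in $E_j$ to some $a'\in E$. For then $a'c$ is equivalent in $E'$ to 1 or to the discriminant of $z$, which lies in $E$.

If $z$ is transcendental, then $\sqrt a\in\bar EE_j$, and regularity gives $a'$. If $z$ has degree 1 there is nothing to prove. If it has degree 2, the norm of $a$ is a square in $E'$, hence in $E$ by statement 2, and Hilbert's Theorem 90 gives $a'$.

Let $z$ have degree $m\ge3$ and splitting field $E^\sharp$. Since $\Gamma'$ is not terminal in the preceding part, (G) shows two things. The group of $z$ over $E'$ is still $\mathfrak S_m$, and the steps of $Y_i$ keep their symmetric groups over $E^\sharp$.

So the square classes of $E^\sharp$ which die in $E^\sharp Y_i$ form an $\mathfrak S_m$-module with a filtration whose quotients have order at most 2. Three-cycles act trivially on it. It contains all products $a_ka_l$ of conjugates of $a$. Hence $a_1a_2\equiv a_2a_3$, and all conjugates of $a$ are equivalent in $E^\sharp$.

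Thus $E^\sharp(\sqrt a)/E$ is Galois, with group a central extension of $\mathfrak S_m$. This extension splits, because it does so over $E'$, where $\sqrt a$ may be replaced by $\sqrt c$. So $a$ is equivalent in $E^\sharp$ to an element of $E$. In $E_j$ the two differ at most by the discriminant, which gives $a'$. ∎

### 5.3. Analysis of the final block

If $\Gamma'$ is a quadric, $\Delta_{\Gamma'}(\ell_k)$ is a square in $Y$, and we omit it from $b$.

**Lemma 5.3.** *Every mirror $\Gamma$ occurring in $b$ commutes with $\Gamma'$.*

*Proof.* Let $F$ be the square-free form defining the odd part of the divisor of $b$ on $\mathrm{Gr}$. It is real, and its components are coisotropic. If $\Gamma'$ is transcendental, the relation $b\equiv f'$ is (4.4), and Proposition 4.6 applies. Let $\Gamma'$ be algebraic, of degree $e$.

By a *path* we mean a trajectory on $\Gamma'$ whose first line is generic in a node of the graph, and whose reflection points are generic in $\Gamma'$, transversal, and consecutively distinct. The variety of all transversal trajectories of a given length at most $t$, with consecutive points distinct, is étale over $\mathrm{Gr}$. It is irreducible by (5.1). So a path defines a valuation of the field of the corresponding subchain, unramified over each of its lines.

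Call a node on $\ell_{k-1}$ *odd* if $b$ has odd order at some valuation of $M_x$ above it. There are finitely many odd nodes. We claim:

**(5.2)** The odd nodes and the components of $F$ lie in finite components of the graph.

Consider the finite set consisting of:

* the components of $F$;
* the nodes on paths of length at most $t$ which start where $f'$ has odd order;
* the nodes on backward paths of length at most $t-1$ which start at an odd node, through a point other than that of an odd valuation.

Since $b\equiv f'$, a path of full length of the first kind ends in a component of $F$. One of the second kind ends where $f'$ has odd order. The neighbours of a component of $F$ are odd nodes. So the set is closed under taking neighbours, which proves (5.2).

For $e=2$, Proposition 4.7 finishes the proof. Let $e\ge3$. By Lemma 4.4, the component of $\operatorname{Tan}\Gamma'$ contains no odd node and no component of $F$. We claim that, for two distinct points $x,x'$ of $\Gamma'$ on $\ell_{k-1}$,
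$$h:=b(x)\,b(x')\ \text{ is a square in }\ L_{k-1}(x,x'). \tag{5.3}$$

For $t=1$ this follows from $b\equiv f'$. For $t\geq2$ choose $x'\ne x_{k-1}$. Then $h$ becomes a square after we adjoin the earlier points of the block. By (G) these steps have degrees $e-2,e-1,e-1,\dots$ and no intermediate fields. This settles $e\ge5$.

If $e=4$, the only alternative is $h\equiv\Delta_{\Gamma'}(\ell_{k-1})$. Take for $x,x'$ the two simple points of a generic tangent line. The discriminant has odd order there and $h$ has even order, so this is impossible.

If $e=3$, then $h$ is the norm of $b$ to $M_{x_{k-1}}$, and it is a square in $Y_{t-1}$. If it is not a square in $M_{x_{k-1}}$, then $h\equiv\Delta_{\Gamma'}(\ell_j)$ in the field of the subchain from some $\ell_j$ to $\ell_{k-1}$. By Lemma 4.4 there is a path of this length starting in $\operatorname{Tan}\Gamma'$. It ends at a node which is not odd. At its valuation the discriminant has odd order and the norm $h$ has even order, a contradiction.

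This proves (5.3). It shows that the parity of $b$ is the same on all edges at a given node on $\ell_{k-1}$. Let $G$ define the nodes where that parity is odd. Then (4.4) holds, and Proposition 4.6 applies. ∎

*Proof of (A).* By Lemma 5.3 and transport, $b\equiv b':=\prod\Delta_\Gamma(\ell_{k-t})$ in $Y$. By Lemma 5.2, $f$ is equivalent in $\Omega'$ to $b'$ or, if $\Gamma'$ is a quadric, possibly to $b'\Delta_{\Gamma'}$. By induction each $\Gamma$ is central or a terminal quadric for the preceding part. Since it commutes with $\Gamma'$, the same holds for the whole chain. ∎

*Proof of (G).* Apply (G) to $\Omega^-$ and adjoin $x_1$. This is a free regular extension, or the passage to the stabilizer of one point. So the group on $\ell_k$ is as stated. By symmetry so is the group on $\ell_0$.

Intersect $\Omega\Sigma_0$ with the splitting field over $\Omega$ of the non-central mirrors on $\ell_k$. The Galois group of the intersection is a quotient of a product of symmetric groups. If it were nontrivial, the intersection would contain a quadratic extension of $\Omega$. So a non-square product of discriminants of non-central mirrors on $\ell_k$ would be equivalent to a product of discriminants on $\ell_0$. This contradicts (A). ∎

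This completes the proof of Proposition 5.1.

*Proof of Theorem 2.5.* We may assume that the chain is reduced. Suppose $k\ge1$. Add to $\mathfrak M$ an ellipsoid $\Gamma$ with distinct axes, neither equal nor confocal to any mirror of the chain. It has no vertex and no continuous symmetry, so it commutes with none of them. But $\Delta_\Gamma(\ell_k)\in L_k\subset L_0$, which contradicts (A). ∎

### 5.4. Discussion

The non-Weyl term of [I2] therefore never occurs for the Dirichlet or Neumann Laplacian in a smooth Euclidean domain. Our argument uses infinite jets and gives no rate, and it leaves the following questions open.

**Problem 5.4.** (i) Does the periodic set have measure zero for boundaries of finite smoothness?

(ii) Does it have measure zero for branching billiards, with refraction as well as reflection, between Euclidean media?

(iii) Can the remainder in Corollary 0.2 be improved, by a logarithm or a power, for all analytic domains?
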